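\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{simplification}[theorem]{Simplification}
\numberwithin{equation}{section}
\newenvironment{proof}{{\it Proof.}}{\hfill$\blacksquare$\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
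\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The minimum time of quantum control systems,\\ up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimum time of every closed $n$-level quantum control system up to a factor polynomial in $n$, whatever the Hamiltonians and the constraints on the controls. It is governed by the most slowly varying quartic function of the state, and for bilinear systems it can be read from one singular value. Agrachev's universal gap is a limiting case.

It follows that reaching all states with a fixed fidelity above $1/2$ takes as long as reaching them exactly, up to a polynomial factor. A parallel theorem holds on compact simple Lie groups.
\end{abstract}

\section{Introduction}

We study the time needed to control a closed quantum system with $n\geq2$ levels. The basic model is
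\begin{equation}\label{sys}
\dot x=Ax+\sum_{i=1}^p u_iB_ix,\tag{$\Sigma$}
\end{equation}
where $x$ is a unit vector of $\C^n$, the matrices $A,B_i$ are skew-adjoint, and the $u_i$ are real $L^\infty$ controls with no prescribed bound. For each ordered pair of unit vectors, take the infimum of the times in which the first can be steered to the second. The supremum over all pairs is the \textbf{minimum time} $T(\Sigma)\in[0,\infty]$.

Agrachev conjectured that, for $\|A\|=1$, the number $T(\Sigma)$ is either zero or at least a universal constant. Gauthier and Rossi \cite{GR} proved this outside the basic spin representations, and Gorodski, Lange, Lytchak and Mendes \cite{GLLM} proved it in general. The gap leaves open how large a positive $T(\Sigma)$ is, and which feature of the matrices decides this. Our goal is to answer these two questions for all systems, up to a polynomial factor.

We allow arbitrary constraints. Let $\UU$ be any nonempty set of skew-adjoint matrices, and consider
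$$\dot x=X(t)x,\qquad X(t)\in\UU,$$
with $X(\cdot)$ bounded and measurable. This includes bounded amplitudes and switched systems, and $\UU$ need not be convex or symmetric. System \eqref{sys} is the case $\UU=A+\mathrm{span}\{B_i\}$. For $F\leq1$, let $T_F$ be the minimum time when a target $y$ counts as reached as soon as the fidelity $|\ip{x(t)}{y}|^2$ is at least $F$. Thus $T:=T_1$ is the minimum time for exact control on the projective space $\PP=\C P^{n-1}$.

\begin{definition}
A \textbf{quartic observable} is a function $q(x)=\ip{Q(x\otimes x)}{x\otimes x}$, where $Q$ is a Hermitian operator on $\Sym^2\C^n$. Let $\osc q=\max q-\min q$ on the unit sphere, and put
$$Xq(x)=\frac{d}{dt}\Big|_{t=0}q(e^{tX}x),\qquad \nu(q)=\sup_{X\in\UU}\ \max_{|x|=1}|Xq(x)|,\qquad \tau=\sup_{\osc q>0}\ \frac{\osc q}{\nu(q)}\in[0,\infty].$$
\end{definition}

An observable needs time at least $\osc q/\nu(q)$ to cross its range, so $T\geq\tau$. Our main result says that there is essentially no other obstruction to fast control. Throughout, $C$ stands for an absolute constant, not always the same.

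\begin{theorem}\label{t-main}
For every $n\geq2$, every $\UU$ and every $F\in(\frac12,1]$,
$$(2F-1)^2\,\tau\ \leq\ T_F\ \leq\ T\ \leq\ Cn^{39}\,\tau .$$
\end{theorem}

In particular $T\leq Cn^{39}(2F-1)^{-2}T_F$. Approximate controllability of \eqref{sys} is known to imply exact controllability \cite{BGRS}. Theorem \ref{t-main} shows that one fixed precision suffices, independently of the dimension, and it bounds the cost of exactness.

\begin{remark}
The threshold $F>\frac12$ is optimal. The exponent $39$ is surely not, but it cannot be lowered below $\frac14$. Both facts are proved in Section \ref{s-examples}.
\end{remark}

For \eqref{sys} the estimate reduces to linear algebra. Write $X^{(2)}$ for $X\otimes1+1\otimes X$ acting on $\Sym^2\C^n$. Let $\mathcal I$ be the space of traceless Hermitian operators on $\Sym^2\C^n$ that commute with all the $B_i^{(2)}$. Let $\sigma$ be the least singular value of the map $Q\mapsto[A^{(2)},Q]$ on $\mathcal I$, for the Hilbert--Schmidt norm, with $\sigma=\infty$ if $\mathcal I=0$.

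\begin{corollary}\label{c-sigma}
Every system \eqref{sys} satisfies
$$\frac1{64n^2\sigma}\ \leq\ T(\Sigma)\ \leq\ \frac{Cn^{41}}{\sigma}.$$
Moreover $T(\Sigma)=0$ if $\mathcal I=0$, and $T(\Sigma)\geq1/(2\|A\|)$ otherwise.
\end{corollary}

The last sentence recovers the known gap. Its proof here uses no classification of groups or representations.

The method also gives the time needed to synthesize gates. Let $G$ be a compact connected Lie group whose Lie algebra $\g$ is simple of dimension $d$, with the norm given by the Killing form. For nonempty $\UU\subset\g$, let $T_G$ be the minimum time of $\dot g=X(t)g$, $X(t)\in\UU$. For a quadratic form $Q$ on $\g$, let $XQ$ be the derivative of $Q\circ\Ad(e^{tX})$ at $t=0$. Define $\osc Q$, $\nu(Q)$ and $\tau_G$ as above, using the unit sphere of $\g$.

\begin{theorem}\label{t-group}
For every such $G$ and $\UU$, we have $\frac12\tau_G\leq T_G\leq Cd^{9}\tau_G$.
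\end{theorem}

\begin{corollary}\label{c-eigen}
For every left-invariant Riemannian metric on such a group $G$, the first positive eigenvalue of the Laplacian satisfies $\lambda_1\cdot\diam(G)^2\leq Cd^{20}$.
\end{corollary}

A bound of this type, depending only on $G$, was conjectured for all compact connected groups by Eldredge, Gordina and Saloff-Coste, who proved it for $SU(2)$; see \cite{EGS,Lauret}. Corollary \ref{c-eigen} gives it for the simple groups, with a polynomial constant.

Minimum times have been computed or estimated for several classes of systems: those coming from symmetric spaces \cite{KBG}, single-input systems \cite{AC}, and recently harmonically degenerate systems \cite{Ch} and large generic ones \cite{CM}. Symmetries of the tensor square are known to decide controllability \cite{ZS}. General lower bounds for the time come from the distance to uncontrollability \cite{BBZ} and from weakly broken symmetries \cite{WB}. Our lower bounds follow the idea of \cite{WB}, combined with Bernstein's inequality as in \cite{CDZ}. The contribution of this paper is the matching upper bound, of which we know no earlier version for general systems.

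The proof borrows three devices. The first is the discounted hull of an orbit, as in the construction of extremal norms \cite{RS}. The second is the inertia ellipsoid, whose Lipschitz dependence on a convex body underlies the Binet--Legendre metric \cite{MT}. The third is a determinant argument from linear bandits \cite{DHK}.

Section \ref{s-lower} contains the lower bounds and two examples. In Section \ref{s-reduction} we reduce the upper bounds to an estimate for the width of a convex body in the Lie algebra, which we prove in Section \ref{s-body}. Section \ref{s-proofs} concludes, and Appendix \ref{appendix} contains three lemmas.

\section{Estimates for the minimum time}\label{s-lower}

\subsection{Lower bounds}

Along a great circle $x\cos t+\xi\sin t$, a quartic observable is a trigonometric polynomial $f$ of degree at most $4$. If $|f|\leq1$, the Bernstein--Szeg\H{o} inequality \cite[Section 5.1]{BE} states that
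\begin{equation}\label{e-BS}
f'^2+16f^2\leq16 .
\end{equation}

\begin{proposition}\label{p-lower}
We have $T_F\geq(2F-1)^2\tau$ for $F\in(\frac12,1]$, and $T_G\geq\frac12\tau_G$.
\end{proposition}
\begin{proof}
Let $\osc q>0$ and $\nu(q)<\infty$. After scaling and adding a multiple of $|x|^4$, the range of $q$ is $[-1,1]$. Start at a minimum point of $q$, and take a maximum point $y$ as the target. Write $F=\cos^2\alpha$ with $0\leq\alpha<\pi/4$. By \eqref{e-BS}, $\arccos q$ is $4$-Lipschitz along great circles, so $q(z)\geq\cos4\alpha$ whenever $|\ip zy|^2\geq F$. Hence $q$ must increase by $1+\cos4\alpha=(2F-1)^2\osc q$, at a rate not exceeding $\nu(q)$.

Now let $Q$ be a quadratic form on $\g$ with $\nu(Q)<\infty$, and suppose $T_G<\infty$. On the unit sphere, $|Q\circ\Ad g-Q|\leq T_G\,\nu(Q)$ for every $g\in G$. The average of $Q\circ\Ad g$ over $G$ is constant on that sphere, since $\g$ is simple. Thus $\osc Q\leq2T_G\,\nu(Q)$.
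\end{proof}

\subsection{Two examples}\label{s-examples}

Let $n=m^2$ with $m\geq2$, and identify $\C^n$ with the $m\times m$ matrices. Consider \eqref{sys} with controls spanning the maps $x\mapsto Bx$ and $x\mapsto xB$, for $B$ skew-adjoint. They generate the action of $U(m)\times U(m)$, whose orbits are classified by the singular values of $x$.

First take $m=2$ and $A=0$. The singular values are $(\cos\alpha,\sin\alpha)$ with $0\leq\alpha\leq\pi/4$. Hence $T_{1/2}=0$, while $T=\infty$. So the condition $F>\frac12$ cannot be relaxed.

Next let $m$ be arbitrary. Let $Ae_{11}=e_{22}$ and $Ae_{22}=-e_{11}$, and let $A$ vanish on the other matrix units. Under $U(m)\times U(m)$, the space $\Sym^2\C^n$ is the sum of the two inequivalent irreducible representations $\Sym^2\otimes\Sym^2$ and $\Lambda^2\otimes\Lambda^2$. Therefore the observables with $\nu<\infty$ are the combinations of $|x|^4$ and $q=\tr(xx^*)^2$. We have $0<\osc q\leq1$ and $q(e^{tA}e_{11})=\frac34+\frac14\cos4t$, so $0<\tau\leq1$.

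On the other hand, the trace norm $\|x\|_1$ is preserved by the controls, and $\|Ax\|_1\leq\sqrt2$ for unit $x$. Going from $e_{11}$ to $\mathrm{Id}/\sqrt m$ raises the trace norm from $1$ to $\sqrt m$. Hence $T/\tau\geq(n^{1/4}-1)/\sqrt2$.

\section{Reduction to a convex body}\label{s-reduction}

We treat the two upper bounds together, as statements about a homogeneous space $M$ of a matrix group $G$.
\begin{description}
\item[(P)] For Theorem \ref{t-main}, $G=SU(n)$, $M=\PP$ and $|X|^2=\tr X^*X$. We replace each element of $\UU$ by its traceless part, which changes neither $T$ nor $\tau$.
\item[(G)] For Theorem \ref{t-group}, $M=G$ and $|X|^2=-\tr(\ad X)^2$. We write $T,\tau$ for $T_G,\tau_G$.
\end{description}
In both cases $d=\dim\g\geq3$ and $\|\ad X\|\leq2|X|$. We may assume $\tau<\infty$, and we fix a real number $\theta>\tau$. Then $\osc q\leq\theta\,\nu(q)$ for every quartic observable in case (P), and for every quadratic form in case (G).

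For $p\in M$ let $\g_p$ be the isotropy algebra. Give $M$ the metric for which $X\mapsto Xp$ is an isometry from $\g_p^\perp$ onto $T_pM$. Its diameter $D$ is $\pi/\sqrt2$ in case (P). In case (G) the Ricci curvature is $\frac14$, so $D\leq2\pi\sqrt d$ by Myers' theorem. Let $\Omega$ be the union of the unit spheres of the spaces $\g_p^\perp$; it is $\Ad$-invariant. In case (G) it is the unit sphere of $\g$. In case (P),
\begin{equation}\label{e-Omega}
\Omega=\big\{\,i(xx^*-yy^*)/\sqrt2\ :\ x,y\text{ orthonormal}\,\big\}.
\end{equation}

Let $R_t\subset G$ be the closure of the set of elements reachable from the identity in time at most $t$ by piecewise constant controls. Then $R_sR_t\subset R_{s+t}$. Let $\mathfrak l$ be the Lie algebra generated by $\UU$.

\begin{simplification}\label{s-convex}
We may assume that $\UU$ is convex. To prove $T\leq t$, it is enough to show that $R_tp=M$ and $\mathfrak l+\g_p=\g$ for every $p\in M$.
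\end{simplification}
\begin{proof}
Suppose these two conditions hold, and let $p,p'\in M$ and $\eta>0$. Krener's theorem \cite[Chapter 3]{Jur} says that, for a bracket-generating family of vector fields, the set reachable from a point in time at most $\eta$ has nonempty interior. Applied to $-\UU$, it gives an open set of points from which $p'$ is reachable in time at most $\eta$. The first condition lets us enter this open set from $p$ in time at most $t$. Hence $T\leq t$.

Passing to the convex hull of $\UU$ changes neither $\tau$ nor $\mathfrak l$. By Trotter's formula it does not change the sets $R_t$ either.
\end{proof}

\subsection{A kick of definite size}

Put $s_0=10\theta$. The next lemma produces a curve of elements of $R_{s_0}$ whose velocity is not too small.

\begin{lemma}\label{l-kick}
There are $X_0,V\in\g$ with $X_0\pm V\in\UU$ and $|V|=1/s_0$, and a piecewise constant function $w$ with $|w|\leq1$, such that
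\begin{equation}\label{e-Z}
Z=\int_0^{s_0}w(t)\Ad(e^{-tX_0})V\,dt\qquad\text{satisfies}\qquad \frac1d\leq|Z|\leq1 .
\end{equation}
Moreover, there is a smooth curve $k:[-1,1]\to G$ with $k(0)=1$ and
\begin{equation}\label{e-kick}
e^{s_0X_0}k(s)\in R_{s_0},\qquad\|\Ad k(s)-1\|\leq2|s|,\qquad|k(s)^{-1}k'(s)-Z|\leq2|s| .
\end{equation}
\end{lemma}
\begin{proof}
Fix $X_1\in\UU$. In case (P) take $q(x)=|\ip xe|^2|x|^2$, where $e$ is a unit eigenvector of $X_1$. In case (G) take $q(\omega)=\ip\omega e^2$, where $e$ is a unit vector commuting with $X_1$. In both cases $\osc q=1$ and $X_1q=0$. So on the unit sphere $|Xq|=|(X-X_1)q|\leq4|X-X_1|$, and therefore $\diam\UU\geq1/(4\theta)>2/s_0$. By convexity, $X_0$ and $V$ exist.

Let $(e_j)$ be an orthonormal basis of $\g$. The $d$ numbers $\int_0^{s_0}|\ip{\Ad(e^{-tX_0})V}{e_j}|\,dt$ have sum at least $s_0|V|=1$, so one of them is at least $1/d$. Let $w$ be the sign of the corresponding analytic function of $t$. This gives \eqref{e-Z}.

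Write $b(t)$ for the integrand in \eqref{e-Z}, so that $\int_0^{s_0}|b|\leq1$. The control $X_0+sw(t)V\in\UU$ produces the trajectory $e^{tX_0}k_t(s)$, where $\partial_tk_t=s\,b(t)k_t$ and $k_0=1$. Hence $\|\Ad k_t(s)-1\|\leq2|s|$. The curve $k=k_{s_0}$ satisfies $k^{-1}k'=\int_0^{s_0}\Ad(k_t^{-1})b(t)\,dt$, and \eqref{e-kick} follows.
\end{proof}

\subsection{From width to reachability}

We transport the direction $Z$ along all trajectories, and discount it by the time spent.

\begin{definition}
For $S\geq s_0$, let $\K_S\subset\g$ be the closed convex hull of
$$\big\{\pm e^{-t/S}\Ad(g^{-1})Z\ :\ t\geq0,\ g\in R_t\big\},$$
and let $N_S(\omega)=\max_{Y\in\K_S}\ip Y\omega$ be its support function.
\end{definition}

The set $\K_S$ is symmetric, lies in the unit ball, and increases with $S$.

\begin{proposition}\label{p-steer}
Suppose that $N_S\geq\beta>0$ on $\Omega$. Then
$$T\leq C(1+D)\,d^2\beta^{-2}\log^3(2d/\beta)\;S .$$
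\end{proposition}
\begin{proof}
We check the two conditions of Simplification \ref{s-convex}. The algebra $\mathfrak l$ contains $Z$ and is invariant under $\Ad R_t$, so $\K_S\subset\mathfrak l$. Hence no element of $\Omega$ is orthogonal to $\mathfrak l$, which means that $\mathfrak l+\g_p=\g$ for all $p$.

Put $s_1=S\log(2/\beta)$. Since $|Z|\leq1$, the hypothesis gives:
\begin{equation}\label{e-detect}
\text{for each $\omega\in\Omega$ there is $g\in R_{s_1}$ with }|\ip Z{\Ad(g)\omega}|\geq\beta/2 .
\end{equation}

\emph{Step 1: one trajectory that detects all of $\Omega$.} We choose $g_1,g_2,\ldots\in R_{s_1}$ successively, and put $h_0=1$,
$$c_l=g_lh_{l-1},\qquad h_l=e^{s_0X_0}c_l,\qquad Z_l=\Ad(c_l^{-1})Z,\qquad \Theta_m=\frac{\beta^2}8\mathrm{Id}+\sum_{l\leq m}Z_l\otimes Z_l .$$
Suppose that $g_1,\ldots,g_{m-1}$ have been chosen, and that some $\omega\in\Omega$ has $\sum_{l<m}\ip{Z_l}\omega^2<\beta^2/8$. Choose $g_m$ by applying \eqref{e-detect} to $\Ad(h_{m-1})\omega$. Then
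$$\ip{Z_m}\omega^2\geq\beta^2/4>\ip{\Theta_{m-1}\omega}\omega .$$
The Cauchy--Schwarz inequality gives $\ip{\Theta_{m-1}^{-1}Z_m}{Z_m}\geq1$, and so $\det\Theta_m\geq2\det\Theta_{m-1}$. Consequently
$$2^m\leq(1+8m/\beta^2)^d$$
for as long as the process continues. Since $2^y\geq0.24\,y^2$ for $y\geq0$, this forces $m\leq40d^2/\beta^2$. Substituting back gives $m\leq Cd\log(2d/\beta)$. The process therefore stops at such an $m$, and then
\begin{equation}\label{e-all}
\max_{l\leq m}|\ip{Z_l}\omega|\geq\gamma:=\frac\beta{\sqrt{8m}}\qquad\text{for all }\omega\in\Omega .
\end{equation}

\emph{Step 2: a ball is reached.} Let $t_1=m(s_0+s_1)$. For $r\in[-1,1]^m$, the product
$$e^{s_0X_0}k(r_m)g_m\cdots e^{s_0X_0}k(r_1)g_1$$
belongs to $R_{t_1}$. It equals $h_m\psi(r)$, where
$$\psi(r)=\big(c_m^{-1}k(r_m)c_m\big)\cdots\big(c_1^{-1}k(r_1)c_1\big).$$
Writing $\|r\|_1=\sum|r_l|$, we get from \eqref{e-kick} that
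\begin{equation}\label{e-pert}
|\psi^{-1}\partial_l\psi(r)-Z_l|\leq2\|r\|_1 .
\end{equation}

Put $\rho=\gamma^2/16$, and let $p,p'\in M$ with $\dist(p,p')\leq\rho$. Choose $r\in[-1,1]^m$ minimizing
$$\dist(\psi(r)p,p')+\frac\gamma4\|r\|_1 .$$
Comparison with $r=0$ gives $\|r\|_1\leq\gamma/4<1$.

Suppose that $\psi(r)p\neq p'$. Let $\omega\in\Omega\cap\g_p^\perp$ be such that $\omega p$ is the initial velocity of a minimizing geodesic from $p$ to $\psi(r)^{-1}p'$. By \eqref{e-all} and \eqref{e-pert}, some $l$ satisfies $|\ip{\psi^{-1}\partial_l\psi(r)}\omega|\geq\gamma/2$. By the first variation formula, moving $r_l$ in the appropriate direction decreases the distance at rate at least $\gamma/2$. The other term increases at rate at most $\gamma/4$, which contradicts minimality.

Hence $\psi(r)p=p'$. We have shown that, for every $p$, the set $R_{t_1}p$ contains the closed ball of radius $\rho$ about $h_mp$.

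\emph{Step 3: iteration.} The same isometry $h_m$ serves for all $p$, and $M$ is a geodesic space. By induction, $R_{jt_1}p$ contains the closed ball of radius $j\rho$ about $h_m^jp$. This ball is $M$ for $j=\lceil D/\rho\rceil\leq1+128mD/\beta^2$. Thus $T\leq jt_1$, which is the asserted bound.
\end{proof}

\section{Study of the convex body}\label{s-body}

It remains to bound $N_S$ from below on $\Omega$, for a value of $S$ that is a polynomial multiple of $\theta$. We put $\Lambda=2d^2$.

\subsection{The study of the inertia form}

Let $W$ be the linear span of $\K_S$. It does not depend on $S$, and $\K_S$ is a convex body in $W$. Let $Y$ be uniformly distributed in $\K_S$, and define a quadratic form on $\g$ by
$$\Gamma_S(\omega)=\E\ip Y\omega^2 .$$
It is positive definite on $W$, and its kernel is $W^\perp$. By Lemma \ref{l-convex},
\begin{equation}\label{e-compare}
\frac{N_S^2}{6d^2}\leq\Gamma_S\leq N_S^2 .
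\end{equation}
The next statement gives a two-sided bound, although the system can only be run forward in time.

\begin{proposition}\label{p-inertia}
For $h\in R_t$, the space $W$ is invariant under $\Ad h$, and
\begin{equation}\label{e-two}
e^{-\Lambda t/S}\,\Gamma_S\leq\Gamma_S\circ\Ad h\leq e^{\Lambda t/S}\,\Gamma_S .
\end{equation}
Consequently, for all $X\in\UU$ and $\omega\in\g$,
\begin{equation}\label{e-slow}
|X\Gamma_S(\omega)|\leq\frac\Lambda S\,\Gamma_S(\omega).
\end{equation}
\end{proposition}
\begin{proof}
If $g\in R_s$, then $gh\in R_{s+t}$. Hence $\Ad(h^{-1})\K_S\subset e^{t/S}\K_S$. In particular $\Ad h$ preserves $W$, acts orthogonally on it, and preserves $W^\perp$. With $d'=\dim W$,
$$\Gamma_S(\Ad(h)\omega)=\frac1{\mathrm{vol}\,\K_S}\int_{\Ad(h^{-1})\K_S}\ip Y\omega^2\,dY\leq e^{(d'+2)t/S}\,\Gamma_S(\omega).$$
So the eigenvalues of $\Gamma_S\circ\Ad h$ relative to $\Gamma_S$ on $W$ are at most $e^{(d'+2)t/S}$. Their product is $1$, so each is at least $e^{-(d'-1)(d'+2)t/S}$. This proves \eqref{e-two}. Take $h=e^{tX}$ and let $t\to0$ to obtain \eqref{e-slow}.
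\end{proof}

\subsection{The study of brackets}

Brackets of elements of $\K_S$ are controlled by a slightly larger body.

\begin{proposition}\label{p-bracket}
Let $S'=\Lambda S$. For all $Y,Y'\in\K_S$ and $\omega\in\g$,
$$|\ip{[Y,Y']}\omega|\leq15\,d^{3/2}\,N_{S'}(\omega).$$
\end{proposition}
\begin{proof}
Give $W$ the Euclidean structure $\Gamma_{S'}$, and write $\|\cdot\|'$ for the corresponding operator norm. By \eqref{e-two},
\begin{equation}\label{e-Adnorm}
\|\Ad(h)^{\pm1}\|'\leq e^{t/(2S)}\qquad\text{for }h\in R_t .
\end{equation}
By \eqref{e-slow}, for $X\in\UU$ the $\Gamma_{S'}$-symmetric part of $\ad X|_W$ has norm at most $1/(2S)\leq1/(2s_0)$. Since $V=\frac12((X_0+V)-(X_0-V))$, the same bound holds for the symmetric part $L_s$ of $L=\ad V|_W$.

The trace of $L^2$ does not depend on the Euclidean structure. Computing it in the original one gives $-\tr L^2\leq4d|V|^2=4d/s_0^2$. The squared Hilbert--Schmidt norm of $L$ for $\Gamma_{S'}$ equals $2\tr L_s^2-\tr L^2$. Hence $\|L\|'\leq\sqrt{9d/2}\,/s_0$. From \eqref{e-Z} and \eqref{e-Adnorm} we now get
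$$\|\ad Z\|'\leq s_0\,e^{s_0/S}\,\|L\|'\leq6\sqrt d .$$

For $Y=\pm e^{-t/S}\Ad(g^{-1})Z$ with $g\in R_t$, we have $\ad Y=\pm e^{-t/S}\Ad(g^{-1})\,\ad Z\,\Ad(g)$. The discount cancels the two factors \eqref{e-Adnorm}, so $\|\ad Y\|'\leq6\sqrt d$. By convexity this holds for all $Y\in\K_S$.

Each such $\ad Y$ preserves $W$ and $W^\perp$. Using $\K_S\subset\K_{S'}$ and \eqref{e-compare}, we conclude that
$$|\ip{[Y,Y']}\omega|=|\ip{Y'}{[Y,\omega]}|\leq N_{S'}([Y,\omega])\leq\sqrt6\,d\;\Gamma_{S'}([Y,\omega])^{1/2}\leq6\sqrt6\,d^{3/2}N_{S'}(\omega).$$
\end{proof}

\subsection{The study of simple groups}

\begin{proposition}\label{p-group}
In case (G), let $S=2\Lambda\theta$. Then $N_S\geq1/(4d^2)$ on $\Omega$.
\end{proposition}
\begin{proof}
All maxima and minima are taken on the unit sphere of $\g$. By \eqref{e-slow},
$$\osc\Gamma_S\leq\theta\,\nu(\Gamma_S)\leq\tfrac12\max\Gamma_S .$$
Since $Z\in\K_S$, formulas \eqref{e-compare} and \eqref{e-Z} give $\max\Gamma_S\geq|Z|^2/(6d^2)\geq1/(6d^4)$. Hence $N_S^2\geq\Gamma_S\geq1/(12d^4)$ on the unit sphere.
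\end{proof}

\subsection{The study of the projective space}

In case (P) the form $\Gamma_S$ may be degenerate, as happens for systems in $\mathfrak{sp}(n/2)$. Only its values on the states are known to be almost constant. Brackets supply the missing information.

\begin{proposition}\label{p-proj}
In case (P), let $\eps=2^{-13}n^{-2}$, $S=\Lambda\theta/\eps$ and $S'=\Lambda S$. Then $N_{S'}\geq1/(132\,n^{12})$ on $\Omega$.
\end{proposition}
\begin{proof}
Let $Y,Y'$ be independent and uniform in $\K_S$. The map $\pi(z)=i(zz^*-\frac1n|z|^2\,\mathrm{Id})$ from $\C^n$ to $\g$ is equivariant, and
$$q(z):=\Gamma_S(\pi(z))=\E\ip{-iYz}z^2$$
is a quartic observable. Let $c$ be its maximum on the unit sphere. By \eqref{e-slow},
$$\osc q\leq\theta\,\nu(q)\leq\theta\Lambda c/S=\eps c .$$
Evaluate $q$ at an eigenvector of $Z$ whose eigenvalue has largest modulus. By \eqref{e-compare}, \eqref{e-Z} and $d\leq n^2$,
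$$c\geq\frac{\|Z\|^2}{6d^2}\geq\frac{|Z|^2}{6nd^2}\geq\frac1{6n^9}.$$

The random Hermitian matrix $H=-iY/\sqrt c$ thus satisfies the hypothesis of Lemma \ref{l-moment}. Take $\omega=i(xx^*-yy^*)/\sqrt2$ as in \eqref{e-Omega}. The lemma gives one of the inequalities
$$\frac2c\,\E\ip Y\omega^2\geq\frac1{16n^2},\qquad\qquad\frac2{c^2}\,\E\ip{[Y,Y']}\omega^2\geq1 .$$
In the first case, $N_{S'}(\omega)^2\geq\Gamma_S(\omega)\geq c/(32n^2)\geq1/(192n^{11})$. In the second case, Proposition \ref{p-bracket} gives $N_{S'}(\omega)\geq c/(22n^3)\geq1/(132n^{12})$. Either bound suffices.
\end{proof}

\section{Proof of main results}\label{s-proofs}

\subsection{Proof of Theorems \ref{t-main} and \ref{t-group}}

The lower bounds are Proposition \ref{p-lower}, and $T_F\leq T$ is clear.

In case (P), apply Proposition \ref{p-steer} with $\beta=1/(132n^{12})$ and with the value $S'\leq Cn^{10}\theta$ of Proposition \ref{p-proj}. This gives
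$$T\leq C\,n^4\cdot n^{24}\log^3(2n)\cdot n^{10}\theta\leq Cn^{39}\theta .$$
In case (G), apply it with $\beta=1/(4d^2)$ and $S=4d^2\theta$, as in Proposition \ref{p-group}. This gives
$$T_G\leq C\,d^{1/2}\cdot d^2\cdot d^4\log^3(2d)\cdot d^2\theta\leq Cd^9\theta .$$
In both cases let $\theta$ decrease to $\tau$. \hfill$\blacksquare$

\subsection{Agrachev's gap and the corollaries}

{\it Proof of Corollary \ref{c-sigma}.} We first deal with the global phase, by showing that $T\leq T(\Sigma)\leq2T$. The first inequality is clear. For the second, assume $T<\infty$. Then some $B_i$ is nonzero; let $e$ be a unit eigenvector of it with nonzero eigenvalue.

Given unit vectors $x,y$, steer $x$ to a multiple of $e$, apply $e^{sB_i}$, and then steer to a multiple of $y$. A suitable $s$ makes the endpoint equal to $y$. Moreover $e^{sB_i}$ is the limit, as $\eta\to0$, of the evolutions $e^{\eta A+sB_i}$ of duration $\eta$. So the set reachable from $x$ within any time greater than $2T$ is dense in the sphere.

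The same construction shows that the connected group with Lie algebra $\mathrm{Lie}(A,B_1,\ldots,B_p)$ is transitive on the sphere. Hence \eqref{sys} is bracket-generating there. Krener's theorem, used as in Simplification \ref{s-convex}, gives $T(\Sigma)\leq2T$.

Now let $q$ correspond to $Q$, so that $Xq$ corresponds to $[Q,X^{(2)}]$. In computing $\tau$ we may take $Q$ traceless. Then $q$ has mean zero on the sphere, so $\max|q|\leq\osc q\leq2\max|q|$. By Lemma \ref{l-polar}, $\nu(q)$ is finite exactly when $Q\in\mathcal I$, and in that case $\nu(q)=\max|Aq|$. The norm comparison in that lemma yields
$$\frac1{64n^2\sigma}\leq\tau\leq\frac{128n^2}\sigma .$$
With Theorem \ref{t-main}, this proves the two-sided estimate, and it gives $T(\Sigma)=0$ when $\mathcal I=0$.

Finally, let $0\neq Q\in\mathcal I$. By \eqref{e-BS}, the gradient of $q$ on the sphere has norm at most $2\osc q$. Hence $\nu(q)\leq2\|A\|\osc q$, and $T(\Sigma)\geq\tau\geq1/(2\|A\|)$. \hfill$\blacksquare$

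\medskip

{\it Proof of Corollary \ref{c-eigen}.} After inversion the metric is right-invariant. Let $\UU\subset\g$ be its unit ball and $X_1,\ldots,X_d$ an orthonormal basis for it. Then $T_G=\diam(G)$.

Let $Q\neq0$ be a traceless quadratic form on $\g$, where traces and Hilbert--Schmidt norms refer to the Killing form. The vector-valued function $g\mapsto Q\circ\Ad g$ has mean zero and constant norm. Its derivative along the right-invariant field $X_a$ is $(X_aQ)\circ\Ad g$. Summing the Poincar\'e inequality over its components gives
$$\lambda_1|Q|_{HS}^2\leq\sum_a|X_aQ|_{HS}^2\leq d^2\nu(Q)^2 .$$
Since $\osc Q\leq2|Q|_{HS}$, we get $\tau_G\leq2d/\sqrt{\lambda_1}$. Now apply Theorem \ref{t-group}. \hfill$\blacksquare$

\appendix
\section{Technical lemmas}\label{appendix}

The first two lemmas are standard.

\begin{lemma}\label{l-convex}
Let $\K$ be a symmetric convex body in a Euclidean space of dimension $d'$, with $1\leq d'\leq d$ and $d\geq3$. Let $Y$ be uniform in $\K$, and let $N=\max_{y\in\K}\ip y\omega$. Then $N^2/(6d^2)\leq\E\ip Y\omega^2\leq N^2$.
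\end{lemma}
\begin{proof}
The upper bound is clear. Assume that $N>0$ is attained at $y_0$. The set
$$\frac1{d'+1}\,y_0+\frac{d'}{d'+1}\,\{y\in\K:\ip y\omega\geq0\}$$
lies in $\K$ and has at least $1/(2e)$ of its volume. On this set and on its negative, $|\ip\cdot\omega|\geq N/(d+1)$. Hence $\E\ip Y\omega^2\geq N^2/(e(d+1)^2)\geq N^2/(6d^2)$.
\end{proof}

\begin{lemma}\label{l-polar}
Let $q$ be the quartic observable of $Q$, and extend $Q$ by zero to $\C^n\otimes\C^n$. For all unit vectors $z_1,\ldots,z_4$,
$$|\ip{Q(z_1\otimes z_2)}{z_3\otimes z_4}|\leq64\max|q|,$$
where the maximum is taken on the unit sphere. In particular $\max|q|\leq|Q|_{HS}\leq64n^2\max|q|$.
\end{lemma}
\begin{proof}
For $|\zeta_j|=1$ we have $|q(\sum\zeta_jz_j)|\leq4^4\max|q|$. The Fourier coefficient of $\zeta_1\zeta_2\bar\zeta_3\bar\zeta_4$ in this function is $4\ip{Q(z_1\otimes z_2)}{z_3\otimes z_4}$.
\end{proof}

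The last lemma is a robust form of the fact that a compact connected unitary group irreducible on $\Sym^2\C^n$ is transitive on $\PP$. It assumes no group structure. Hermitian products are linear in the first variable.

\begin{lemma}\label{l-moment}
Let $H,H'$ be independent copies of a bounded random traceless Hermitian $n\times n$ matrix. Suppose that
$$|\E\ip{Hz}z^2-1|\leq\eps:=2^{-13}n^{-2}\qquad\text{for all unit vectors }z .$$
For orthonormal $x,y$, put $\Delta(L)=\ip{Lx}x-\ip{Ly}y$. Then
$$\E\,\Delta(H)^2\geq\frac1{16n^2}\qquad\text{or}\qquad\E\,|\Delta([H,H'])|^2\geq1 .$$
\end{lemma}
\begin{proof}
Suppose that the first inequality fails. Write $H_{zw}=\ip{Hz}w$ and $\eta=128\eps=1/(64n^2)$. Apply Lemma \ref{l-polar} to the observable $\E\ip{Hz}z^2-|z|^4$. For unit vectors $z,z',w,w'$, it gives
\begin{equation}\label{e-pol}
\Big|\,\E\big(H_{zw}H_{z'w'}+H_{zw'}H_{z'w}\big)-\ip zw\ip{z'}{w'}-\ip z{w'}\ip{z'}w\,\Big|\leq\eta .
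\end{equation}

Take $w=z$ in \eqref{e-pol}, and sum over $z'=w'$ in an orthonormal basis. Since $\tr H=0$,
\begin{equation}\label{e-norm}
\big|\,\E|Hz|^2-(n+1)\big|\leq n\eta,\qquad\text{and so}\qquad\E|H|_{HS}^2\leq2n^2 .
\end{equation}
Next take $z=w=x$ and $z'=w'=y$. Since $2\,\E H_{xx}H_{yy}\geq2-2\eps-\E\Delta(H)^2$, we obtain
\begin{equation}\label{e-off}
\E|H_{xy}|^2\leq\eta+\eps+\frac1{32n^2}\leq\frac1{16n^2}.
\end{equation}

Put $a=Hx-H_{xx}x\in x^\perp$ and $b=Hy-H_{yy}y\in y^\perp$. In orthonormal bases $(e_j)$ of $x^\perp$ and $(f_k)$ of $y^\perp$, their coordinates are $a_j=H_{xe_j}$ and $b_k=H_{yf_k}$. Write $\|a\bar b\|$ for the Hilbert--Schmidt norm of the matrix $(\E\,a_j\bar b_k)$, and use the same notation for the other products. We have three estimates.
\begin{itemize}
\item By \eqref{e-norm}, $\E|a|^2\geq n-n\eta-\eps\geq n-1$. This is the trace of the matrix $(\E\,a_j\bar a_k)$, which has size $n-1$. So $\|a\bar a\|\geq1$, and likewise $\|b\bar b\|\geq1$.
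\item By \eqref{e-pol} with $z=z'=x$, we have $|\E\,a_ja_k|\leq\eta/2$. So $\|aa\|\leq\frac12$, and likewise $\|bb\|\leq\frac12$.
\item By \eqref{e-pol} with $(z,w,z',w')=(x,e_j,f_k,y)$, we have $|\E\,a_j\bar b_k+\E H_{xy}H_{f_ke_j}|\leq\eta$. With \eqref{e-norm} and \eqref{e-off}, this gives
$$\|a\bar b\|\leq n\eta+\E\big(|H_{xy}|\,|H|_{HS}\big)\leq n\eta+\frac{\sqrt2}4\leq\frac12 .$$
\end{itemize}

Define $a',b'$ in the same way from $H'$. Then $\Delta([H,H'])=2i\,\mathrm{Im}\,\zeta$, where $\zeta=\ip{a'}a-\ip{b'}b$. By independence,
$$\E|\zeta|^2=\|a\bar a\|^2+\|b\bar b\|^2-2\|a\bar b\|^2,\qquad\E\,\zeta^2=\|aa\|^2+\|bb\|^2-2\|ab\|^2 .$$
Therefore
$$\E|\Delta([H,H'])|^2=2\,\E|\zeta|^2-2\,\E\,\zeta^2\geq2\Big(2-\frac12\Big)-2\cdot\frac12=2 .$$
\end{proof}

\end{document}
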